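# The low-density frog model: exact speed, round shape and the Brunet–Derrida correction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fukushima and Kubota determined, up to multiplicative constants, the time constant of the frog model on $\mathbb Z^d$, $d\ge2$, as the density of frogs tends to zero. We find the exact constant and prove that the rescaled limit shape converges to a Euclidean ball, which answers their question. We also determine the second-order term. It is a logarithmic correction of Brunet–Derrida type and is the same in every direction.

## 1. The result

Let $d\ge2$. Each site $x\in\mathbb Z^d$ is independently *occupied* by a frog ($\omega(x)=1$) with probability $r$. Each site also carries an independent discrete-time simple random walk $S^x$ started there. Let $H(x,z)$ be the hitting time of $z$ by $S^x$ if $x$ is occupied, and $\infty$ otherwise. The passage time is
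$$T(x,z)=\inf\Big\{\sum_{i<n}H(x_i,x_{i+1}):\ x_0=x,\ x_n=z\Big\}.$$
We write $T_U(x,z)$ for the infimum restricted to $x_0,\dots,x_{n-1}\in U$. It depends only on $(\omega(x),S^x)_{x\in U}$.

The shape theorem of Alves, Machado, Popov and Ravishankar [2] provides a norm $\mu_r$, the *time constant*, whose unit ball $\mathcal B_r$ has the following property. Almost surely on $\{\omega(0)=1\}$, for every $\epsilon>0$ and all large $t$,
$$(1-\epsilon)t\mathcal B_r\cap\mathbb Z^d\subset\{z:T(0,z)\le t\}\subset(1+\epsilon)t\mathcal B_r .$$

**Previous results.** To my knowledge, the best result on $\mu_r$ as $r\to0$ is that of Fukushima and Kubota [10]:
$$A_1\delta_d(r)\|x\|_1\le\mu_r(x)\le A_2\delta_d(r)\|x\|_1,\qquad \delta_2(r)=\sqrt{|\log r|/r},\quad \delta_d(r)=r^{-1/2}\ \ (d\ge3),$$
with unspecified constants $A_1,A_2$. In [10, §1.4] they leave open whether the rescaled shape converges to a Euclidean ball. The later paper of Can, Kubota and Nakajima [7] determines the upper large deviations of $T$ at $r=1$.

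**New result.** Write $|x|$ for the Euclidean norm. For $d\ge3$ let $\gamma_d$ be the probability that simple random walk never returns to its starting point. Put
$$\lambda=\begin{cases}\pi r/|\log r|,&d=2,\\ \gamma_d\,r,&d\ge3,\end{cases}\qquad N=\begin{cases}|\log r|,&d=2,\\ r^{-(d-2)/2},&d\ge3,\end{cases}\qquad L=\log N .$$

**Theorem 1.** *Let $d\ge2$. There are a constant $C$ and a function $\varepsilon(r)\to0$ such that, for all small $r$ and all $x\in\mathbb R^d\setminus\{0\}$,*
$$1+\frac{\pi^2-\varepsilon(r)}{2L^2}\ \le\ \sqrt{\frac{2\lambda}{d}}\;\frac{\mu_r(x)}{|x|}\ \le\ 1+\frac{\pi^2}{2L^2}+C\,\frac{\log L}{L^3}.$$
*In particular, uniformly in $x$,*
$$\mu_r(x)=|x|\sqrt{\frac{|\log r|}{\pi r}}\left(1+\frac{\pi^2+o(1)}{2(\log|\log r|)^2}\right)\qquad(d=2),$$
$$\mu_r(x)=|x|\sqrt{\frac{d}{2\gamma_d r}}\left(1+\frac{2\pi^2+o(1)}{(d-2)^2(\log r)^2}\right)\qquad(d\ge3).$$

Thus $\delta_d(r)\mathcal B_r$ converges to the Euclidean ball of radius $\sqrt\pi$ if $d=2$, and of radius $\sqrt{2\gamma_d/d}$ if $d\ge3$.

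The leading term corresponds to branching Brownian motion with branching rate $\lambda$. An analogous first-order formula for the biased voter model is due to Durrett, Foo and Leder [8]. A relative correction $\pi^2/(2\log^2N)$ to the speed of a front was predicted by Brunet and Derrida [6]. Corrections of this form were proved for several one-dimensional models [4, 14, 15]. Here $N$ is the order of the number of frogs in a ball of radius $\lambda^{-1/2}$.

**Method.** Both inequalities come from one point-to-point estimate, Proposition 3. A percolation argument turns it into the upper bound on $\mu_r$. For the lower bound, it shows that a geodesic can rarely fall far behind its own earlier pace, since other frogs would overtake it.

Several ingredients are borrowed. The weight $e^{\beta y}\sin(\pi y/D)$ comes from branching Brownian motion with absorption [11, 5]. Splicing frog trajectories into one walk is used in [3, 10], and percolation is used in [10]. The change of measure in Section 5 is a spine construction in the sense of [13]. Lemma 4 is a variant of a lemma of Can, Kubota and Nakajima reproduced as [10, Proposition 3.2].

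## 2. Scaling and random walk estimates

Throughout, $r$ is small. Constants $c,C>0$ depend only on $d$ and on parameters that are fixed before $r\to0$. "With high probability" (w.h.p.) means with probability $1-o(1)$ as $r\to0$. The set $B(x,\rho)$ is a Euclidean ball.

**From now on we rescale.** The lattice is $\mathbb L=a\mathbb Z^d$ with $a=\sqrt{2d\lambda}$, and each step takes time $\lambda$. We keep the symbols $S,H,T$. Durations of walks are rounded up to multiples of $\lambda$. A walk $S$ from $0$ now has covariance $2tI$ at time $t$, and
$$ra^{-d}\asymp N .$$
Both $\lambda$ and $N^{-c}$ are smaller than every power of $1/L$.

The limit shape becomes $(a/\lambda)\mathcal B_r$. For a unit vector $e$, let $h(e)$ be the maximum of $x\cdot e$ over this shape. A compact convex set with $h_-\le h(e)\le h_+$ for all $e$ lies between $B(0,h_-)$ and $B(0,h_+)$. Since $a/\lambda=2\sqrt{d/(2\lambda)}$, it suffices to prove that, uniformly in $e$,
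$$2-\frac{\pi^2}{L^2}-C\frac{\log L}{L^3}\ \le\ h(e)\ \le\ 2-\frac{\pi^2-o(1)}{L^2}.\tag{1}$$

Let $\tau$ be $L^{-4d-16}$ rounded up to a multiple of $\lambda$, and set
$$M=\lceil\tau^{-2}\rceil,\qquad D=\log(N\tau^{d+4}),\qquad \beta=\sqrt{1-\pi^2/D^2},\qquad v=2\beta,$$
$$\rho=\lceil L^{1/4}\rceil,\qquad m_*=\lceil N\rho^{d-2}\rceil .$$
Then $D=L-O(\log L)$ and $v=2-\pi^2/L^2+O(L^{-3}\log L)$.

Let $R(t)=\{S_s:s\le t\}$ and $S_t^*=\max_{s\le t}|S_s|$. We use four standard facts.

**(R1)** Uniformly for $\tau^2\le t\le L$, we have $r\,\mathbb E|R(t)|=t(1+O(N^{-c}))$, and $r|R(t)|/t\to1$ in probability.

This is a rescaling of the results of Dvoretzky and Erdős [9]. The range of an $n$-step walk satisfies the weak law of large numbers. Its mean is $\gamma_dn+O(\sqrt n)$ for $d\ge3$, and $\frac{\pi n}{\log n}\big(1+O(\frac{\log\log n}{\log n})\big)$ for $d=2$.

**(R2)** $\mathbb E|R(t)|^k\le k!\,(\mathbb E|R(t)|)^k$ for integers $k\geq1$. To see this, order the $k$ hitting times and apply the strong Markov property.

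**(R3)** $\mathbb P(S_t^*\ge u)\le Ce^{-cu^2/t}$ and $\sup_x\mathbb P(S_t=x)\le Ca^dt^{-d/2}$.

**(R4)** $\mathbb P(x\in R(\rho^2))\ge c/m_*$ for every site $x$ with $|x|\le2\rho$.

This is a rescaling of [1, Theorem 2.2]. On $\mathbb Z^d$, a site $z\ne0$ is hit within $n\ge|z|^2$ steps with probability at least $c/\log(1+|z|)$ if $d=2$, and at least $c|z|^{2-d}$ if $d\ge3$.

The next lemma controls the interaction between frogs. It needs no information on the shape of the set $A$.

**Lemma 2.** *If $A\subset\mathbb L$ and $a^d|A|\le\tau^{d+1}$, then $r\,\mathbb E|R(\tau)\cap A|\le C\tau^2$.*

*Proof.* By (R1), sites visited by time $\tau^2$ contribute at most $C\tau^2$. By the Markov property and (R3), the other sites contribute at most
$$r\sum_{z\in A}\sum_x\mathbb P(S_{\tau^2}=x)\,\mathbb P(z-x\in R(\tau))\le Ca^d\tau^{-d}|A|\;r\,\mathbb E|R(\tau)|\le C\tau^2.\qquad\square$$

## 3. A point-to-point estimate

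Let $U(x,z)$ be the set of sites within distance $|z-x|^{3/5}$ of the segment $[x,z]$.

**Proposition 3.** *There is a constant $C_0$ such that, with $\Theta(u)=(u+L)/v+C_0\sqrt L$,*
$$p:=\sup_{L^2\le|z-x|\le2L^4}\mathbb P\Big(T_{U(x,z)}(x,z)>\Theta(|z-x|)\ \Big|\ \omega(x)=1\Big)\longrightarrow0\qquad(r\to0).$$

In this section we take $x=0$, condition on $\omega(0)=1$, and write $U=U(0,z)$. All estimates are uniform in $z$.

### 3.1 Exploration

We reveal the model gradually. Let $A$ be the current set of *tested* sites, meaning those at which $\omega$ has been revealed. Initially $A=\{0\}$.

A *particle* consists of a frog whose home site has been tested, a revealed initial segment of its walk, and a number called its *clock*. Its position is the endpoint of the segment. Initially the only particle is the frog at $0$, with clock $0$.

To *run* a particle for time $u$ is to reveal the next $u$ time units of its walk and add $u$ to its clock. We may then test any untested sites it has just visited. Each frog found becomes a particle located at its home, with the updated clock of its finder. Particles may be discarded at any time.

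The unrevealed occupation variables and walk increments are always independent of the past, with their original laws. We will only run frogs whose homes are in $U$. By induction, every site $x$ visited during a run then has $T_U(0,x)$ at most the clock at the end of that run.

**Lemma 4 (growth).** *Fix an integer $k\ge1$. Suppose that $a^d|A|\le1$, and that $m\ge\rho/4$ particles with a common clock lie in a ball $B$ of radius $\rho$ with $B\cap\mathbb L\subset U$. Then w.h.p., in additional time $O(k\rho^2)$, we obtain $\min(m\rho^k,m_*\rho)$ particles in $B$ with a common clock. The expected number of sites tested is at most $Cm\rho^{k+1}/r$.*

*Proof.* Split the untested sites of $B$ into $k$ sets $B_1,\dots,B_k$ with $r|B_i|\ge cN\rho^d$. Suppose round $i$ begins with $m'$ particles. Run $n=\min(m',m_*)$ of them for time $\rho^2$, and test the sites of $B_i$ that they visit. Let $Z$ be $r$ times the number of these sites. By (R4),
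$$\mathbb EZ\ge r|B_i|\,(1-e^{-cn/m_*})\ge cn\rho^2 .$$
Removing one walk changes $Z$ by at most $r$ times the size of its range. The Efron–Stein inequality, (R1) and (R2) therefore give $\operatorname{Var}Z\le Cn\rho^4$.

The number of frogs found has mean $\mathbb EZ$ and variance at most $\mathbb EZ+\operatorname{Var}Z$. It is thus at least $n\rho$ with probability $1-O(1/n)=1-o(1)$. Keep exactly $n\rho$ of the new particles and discard all others. After $k$ rounds we have the stated number. By (R1), each round tests at most $2n\rho^2/r$ sites on average. $\square$

A *move* of a particle at $x$ with clock $s$ consists in running it for time $\tau$ and testing all untested sites that it visits. The *children* of the move are the particle itself at its new position and the newly found particles. Any of them at distance more than $1/L$ from $x$ is discarded and is not counted as a child. Write $\mathcal L=\partial_s+\Delta+1$.

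**Lemma 5 (one move).** *Suppose that $a^d|A|\le\tau^{d+1}$. Let $f$ and its derivatives up to order three be bounded by $\Gamma$ on $[s,s+\tau]\times B(x,1)$. Then, conditionally on the past,*
$$\mathbb E\sum_{\text{children }x'}f(s+\tau,x')=f(s,x)+\tau\mathcal Lf(s,x)+O(\Gamma\tau^{3/2}).$$
*The number of children has conditional second moment at most $C$.*

*Proof.* Put $g(u)=f(s+\tau,x+u)\mathbf 1\{|u|\le1/L\}$. The expectation equals
$$\mathbb E\,g(S_\tau)+r\,\mathbb E\sum_{u\in R(\tau)\setminus(A-x)}g(u).$$
By (R3), $\mathbb P(S^*_\tau>1/L)\le\tau^3$. Taylor's formula shows that the first term is $f+\tau(\partial_s+\Delta)f+O(\Gamma\tau^{3/2})$, evaluated at $(s,x)$.

In the second term, replace $g(u)$ by $f(s,x)$. By Cauchy–Schwarz and (R1)–(R3), the error is at most
$$C\Gamma\,\mathbb E\big[r|R(\tau)|\,(\tau+S_\tau^*+\mathbf 1\{S^*_\tau>1/L\})\big]\le C\Gamma\tau^{3/2}.$$
Moreover $r\,\mathbb E|R(\tau)\setminus(A-x)|=\tau+O(\tau^2)$, by (R1) and Lemma 2. This proves the formula.

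The number of children is dominated by $1+\mathrm{Bin}(|R(\tau)|,r)$, which gives the last claim. $\square$

### 3.2 Proof of Proposition 3

**Step 1: start.** Run the first frog for time $\rho$ and test its range. By (R1) and (R3), w.h.p. it finds at least $\lceil\rho/4\rceil$ frogs in $B(0,\rho)$. Keep that many and apply Lemma 4, with $k=k(d)$ so large that $\rho^{k-d}\ge M$.

By the pigeonhole principle, w.h.p. there is $\xi\in B(0,\rho)$ such that $B(\xi,1)$ contains $M$ particles. Keep exactly $M$ of them. This step takes time $O(\rho^2)$. It also has $\mathbb E[a^d|A|]\le L^C/N$, so w.h.p.
$$a^d|A|\le\tau^{d+1}/2 .\tag{2}$$
Condition on such an outcome, and measure clocks from the end of this step.

**Step 2: a moving tube.** Put $b=|z-\xi|\in[L^2/2,3L^4]$ and $e=(z-\xi)/b$. Let $x_\perp$ be the component of $x-\xi$ orthogonal to $e$, and let
$$y=y(s,x)=(x-\xi)\cdot e-vs+D-2 .$$
Let $t$ be the least multiple of $\tau$ with $y(t,z)\le0$. Then
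$$|y(t,z)|\le2\tau,\qquad D^2/4\le t\le b-1,\qquad t\le(|z|+L)/v+\rho .\tag{3}$$
The *tube* at time $s\in[0,t]$ is the region $\{0<y<D,\ |x_\perp|\le b^{3/5}/2\}$. Its sites belong to $U$, because $b^{3/5}\gg L$. The initial particles lie in the tube and have $y\in[D-3,D-1]$.

For $j=0,\dots,t/\tau-1$ in turn, move the particles with clock $j\tau$ one at a time, discarding children outside the tube. Stop altogether if $a^d|A|$ exceeds $\tau^{d+1}$; call this *overflow*. Lemma 5 then applies to every move that is made. Let $\mathcal G_j$ be the collection of retained particles with clock $j\tau$, and put
$$\Lambda=Me^{\beta D}\asymp N\tau^{d+2}.$$

Since $v=2\beta$ and $1-\beta^2=\pi^2/D^2$, every smooth function $g(s,y,x_\perp)$ satisfies
$$\mathcal L(e^{\beta y}g)=e^{\beta y}\big(\partial_sg+\partial_y^2g+\Delta_\perp g+\pi^2D^{-2}g\big).\tag{4}$$

**Step 3: overflow is unlikely.** Let
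$$\bar F=e^{\beta y}\sin\frac{\pi(y+2/L)}{D+4/L}.$$
In the tube, $\bar F\ge cL^{-2}e^{\beta y}$, and (4) gives $\mathcal L\bar F\le CL^{-4}\bar F$.

The value of $y$ changes by at most $2/L$ from parent to child, so $\bar F\ge0$ at every child. By Lemma 5, the expected sum of $\bar F$ over the retained children of a move is at most the parent's value times
$$1+C\tau L^{-4}+CL^2\tau^{3/2}\le1+C'\tau L^{-4}.$$
Since $t\le3L^4$, it follows that
$$\mathbb E\sum_{\mathcal G_j}e^{\beta y}\le CL^2\Lambda\quad(j\le t/\tau),\qquad\mathbb E\sum_{\text{moves}}e^{\beta y}\le CL^6\Lambda/\tau .\tag{5}$$
In the second sum $y$ is evaluated at the parent.

As $y>0$, the second bound also bounds the expected number of moves. Each move tests at most $2\tau/r$ sites in conditional mean. By (2) and Markov's inequality,
$$\mathbb P(\text{overflow})\le\frac{CL^6\Lambda}{N\tau^{d+1}}\le CL^6\tau\to0 .$$

**Step 4: many particles arrive near $z$.** Write $u=1+t-s\ge1$ and define $F=e^{\beta y}\phi\psi$, where
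$$\phi=\frac2D\sum_{j\ge1}e^{-\pi^2(j^2-1)u/D^2}\sin\frac{j\pi y}D\,\sin\frac{j\pi}D,\qquad\psi=u^{-(d-1)/2}e^{-|x_\perp|^2/(4u)}.$$
For $y\in[0,D]$, the function $\phi$ is $e^{\pi^2u/D^2}$ times the Dirichlet heat kernel of $\partial_y^2$ on $[0,D]$, from $y$ to $1$ at time $u$. We need the following properties.

(a) $\mathcal LF=0$, by (4). Also $F$ and its derivatives up to order three are $O(e^{\beta y})$. Indeed, $u\ge1$ and $D^{-1}\sum_j(j/D)^ne^{-\pi^2(j^2-1)/D^2}\le C_n$ for each $n\ge0$.

(b) $\phi$ is nonnegative on $[0,D]$ and odd about $0$ and $D$. Hence $F\le0$ for $y\in[-1,0]\cup[D,D+1]$. If $|x_\perp|>b^{3/5}/2$, then $\psi\le e^{-b^{1/5}/16}\le\tau^2$, because $u\le b$.

(c) Every initial particle has $F\ge cL^{-2d-1}e^{\beta D}$. To see this, note that $u\ge D^2/4$ at $s=0$. Since $|\sin j\alpha|\le j|\sin\alpha|$ and $\sum_{j\ge2}j^2e^{-\pi^2(j^2-1)/4}<1/2$, the series is at least half its first term. So $\phi\ge cL^{-3}$. Also $\psi\ge cL^{-2(d-1)}$.

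(d) In the tube at time $t$, we have $0\le F\le Ce^{\beta y}e^{-((y-1)^2+|x_\perp|^2)/4}\le C'$. This holds because the Dirichlet kernel is at most the free kernel.

Let $\Phi$ be the sum of $F$ over the current particles, each evaluated at its own clock. By (c), its initial value satisfies $\Phi_0\ge cL^{-2d-1}\Lambda$. By Lemma 5, (a) and (b), the increment $\delta\Phi$ in a move satisfies
$$\mathbb E[\delta\Phi\mid\text{past}]\ge-C\tau^{3/2}e^{\beta y},\qquad\mathbb E[(\delta\Phi)^2\mid\text{past}]\le Ce^{\beta D}e^{\beta y}.$$
The number of moves is bounded by a deterministic constant depending on $r$. Take the Doob decomposition of $\Phi$ along the moves, and use (5).

The expected total negative drift is at most
$$CL^6\tau^{1/2}\Lambda\le CL^{-2d-2}\Lambda=o(\Phi_0).$$
The second moment of the martingale part is at most
$$CL^6\Lambda^2/(M\tau)\le CL^6\tau\Lambda^2=o(\Phi_0^2).$$
So w.h.p. there is no overflow and $\sum_{\mathcal G_{t/\tau}}F\ge\Phi_0/2$.

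By (3), (d) and (5), the particles outside $B(z,\rho)$ contribute to this sum an expected amount at most $Ce^{-c\rho^2}L^2\Lambda=o(\Phi_0)$. Each particle inside contributes at most $C'$. Hence w.h.p. the ball $B(z,\rho)$ contains at least $c\Phi_0\ge N\tau^{d+3}$ particles with clock $t$.

**Step 5: hitting $z$.** Apply Lemma 4 in $B(z,\rho)$, with $k=k(d)$ so large that $N\tau^{d+3}\rho^k\ge m_*\rho$. W.h.p. this gives $m_*\rho$ particles in that ball. Run them for time $\rho^2$. By (R4), they all miss $z$ with probability at most $e^{-c\rho}$.

The total time used is $t+O(\rho^2)$. By (3), this is at most $\Theta(|z|)$ if $C_0$ is large. $\square$

## 4. The lower bound in (1)

Fix orthogonal unit vectors $e,e'$ and a large constant $b$. Put $\ell=L^4$. For integers $i\ge0$ and $j$ with $i+j$ even, choose a set $\Pi_{i,j}$ of $\lceil b/r\rceil$ sites within distance $1$ of $i\ell e+j\ell^{3/5}e'$. This is possible because $ra^{-d}\to\infty$. If $x\in\Pi_{i,j}$ and $z\in\Pi_{i+1,j\pm1}$, then $\ell-2\le|z-x|\le\ell+L$.

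Call the oriented edge $(i,j)\to(i+1,j\pm1)$ *open* if both sets contain an occupied site and
$$T_{U(x,z)}(x,z)\le\Theta(\ell+L)$$
for all occupied $x$ in the first set and all occupied $z$ in the second. The time $T_U(x,z)$ does not depend on $\omega(z)$. By Proposition 3, an edge is therefore closed with probability at most $2e^{-b}+(b+1)^2p$.

The state of an edge depends only on sites within distance $2\ell^{3/5}$ of the corresponding segment. So the edges are finitely dependent, with a range that does not depend on $r$, $b$ or $e$.

By the theorem of Liggett, Schonmann and Stacey [12], such a family dominates independent percolation with any prescribed parameter below $1$, once its marginals are close enough to $1$. Oriented percolation in the plane has critical parameter below $1$. Take $b$ large and then $r$ small. With positive probability there is then an infinite open oriented path from $(0,0)$.

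On this event there are occupied sites $x_0\in\Pi_{0,0},x_1,x_2,\dots$ with
$$(x_i-x_0)\cdot e\ge i\ell-2,\qquad T(x_0,x_i)\le i\,\Theta(\ell+L).$$
The shape theorem holds almost surely from every occupied site. Hence
$$h(e)\ge\frac{\ell}{\Theta(\ell+L)}=v-O(L^{-3})\ge2-\frac{\pi^2}{L^2}-C\frac{\log L}{L^3}.$$

## 5. The upper bound in (1)

Fix $\kappa\in(0,\pi^2)$ and put $V=2-\kappa/L^2$. We show that $h(e)\le V$ for all unit vectors $e$ once $r$ is small. We condition on $\omega(0)=1$.

### 5.1 A Brownian estimate

Let $W$ be real Brownian motion with $\operatorname{Var}W_t=2t$, and let
$$\mathcal D_K=\{W_t-W_s\ge-1\text{ whenever }s\ge0\text{ and }s+1\le t\le K\}.$$

**Lemma 6.** *There are $K>1$ and $\eta>0$ such that $e^{\kappa K}\,\mathbb E[e^{-\eta W_K};\mathcal D_K]<1$.*

*Proof.* Choose $\epsilon>0$ and $\kappa'$ with $\kappa<\kappa'<\pi^2/(1+2\epsilon)^2$. A path from $0$ with oscillation at most $1+\epsilon$ stays in one of $O(1/\epsilon)$ fixed intervals of length $1+2\epsilon$. The probability of this during time $u$ is at most $C_\epsilon e^{-\pi^2u/(1+2\epsilon)^2}$. Fix an integer $k\ge2$ such that, for $u=k-1$, this bound is at most $q_0:=\frac12e^{-\kappa'k}$.

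For a large integer $n$, set $K=nk+1$ and $\eta=n^{2/3}$. Write $\overline W_u=\max_{s\le u}W_s$. On $\mathcal D_K$ we have $W_K\ge\overline W_{nk}-1\ge-1$. So the event $\{\overline W_{nk}>\eta\}$ contributes at most $e^{\eta-\eta^2}$ to the expectation.

Suppose instead that $\mathcal D_K$ holds and $\overline W_{nk}\le\eta$. Then $\overline W_{(i+1)k}\le\overline W_{ik}+\epsilon$ for all but at most $\eta/\epsilon$ of the indices $0\le i<n$. For each such index, $W$ stays in $[\overline W_{ik}-1,\overline W_{ik}+\epsilon]$ during $[ik+1,(i+1)k]$. Its oscillation on that interval is therefore at most $1+\epsilon$.

Oscillations on disjoint intervals are independent, and there are at most $2^n$ possible sets of indices. Hence
$$\mathbb E[e^{-\eta W_K};\mathcal D_K]\le e^{\eta-\eta^2}+e^\eta\,2^nq_0^{\,n-\eta/\epsilon}\le e^{-\kappa'kn+o(n)} .$$
Take $n$ large. $\square$

Fix these $K$ and $\eta$. In this section $\ell=2KL^2$.

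### 5.2 Slow stretches of a geodesic are unlikely

A *marked path* of duration $u$ is a nearest-neighbour path $(X_s)_{s\le u}$ from $0$, together with times $0<t_1<\dots<t_m\le u$ in $\lambda\mathbb N$, called *marks*. Put $t_0=0$, $t_{m+1}=u$ and $x_i=X_{t_i}$.

The marked path is *realised* if $x_0,\dots,x_m$ are distinct and occupied, and
$$S^{x_i}_s=X_{t_i+s}\qquad(0\le s\le t_{i+1}-t_i,\ \ 0\le i\le m).$$
In that case $T(0,X_s)\le s$ for all $s$. It is *geodesic* if, in addition, $T(0,x_i)=t_i$ for all $i\le m$.

Each mark of a geodesic marked path is the time of the first visit of $X$ to the corresponding site. Initial segments of geodesic marked paths are geodesic. If $T(0,z)<\infty$, a minimising chain gives a geodesic marked path of duration $T(0,z)$ that ends at $z$.

Let $\sigma$ be the first multiple of $\tau$ with $X_\sigma\cdot e\ge\ell$. The part of the marked path up to time $\sigma$ is its first *block*. The *slab* of this block is $\{x:0<x\cdot e<\ell\}$. Later blocks and slabs are defined in the same way, after moving the space-time origin to the end of the previous block. The slabs are disjoint, and none contains $0$.

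Call a block *slow* if it has marks $s<s'$ whose sites $x=X_s$ and $x'=X_{s'}$ satisfy
$$L^2\le|x'-x|\le2L^4,\qquad U(x,x')\subset\text{the slab of the block},\qquad s'-s>\Theta(|x'-x|).\tag{6}$$

**Lemma 7.** *A given marked path with duration $u$, $m$ marks and $n$ slow blocks is geodesic with probability at most $r^m(2d)^{-u/\lambda}p^n$.*

*Proof.* We may assume that $x_0,\dots,x_m$ are distinct. The path is then realised with probability $r^m(2d)^{-u/\lambda}$. Condition on this event.

Define a new configuration on $\mathbb L\setminus\{0\}$. For $1\le i\le m$, replace the walk at $x_i$ by the unused continuation $\big(S^{x_{i-1}}_{t_i-t_{i-1}+s}\big)_{s\ge0}$ of the previous frog. Leave everything else unchanged. The new configuration has the original product law, except that $x_1,\dots,x_m$ are occupied. Denote its hitting and passage times by $H'$ and $T'$.

If the path is geodesic, then
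$$T(0,z)\le T(0,x)+H'(x,z)\qquad\text{for all }x\ne0\text{ and all }z.$$
For $x\notin\{x_1,\dots,x_m\}$ this is the triangle inequality. For $x=x_i$ it follows from
$$T(0,z)\le t_{i-1}+H(x_{i-1},z)\le t_i+H'(x_i,z)$$
and $t_i=T(0,x_i)$.

In each slow block fix one pair of marks as in (6). Summing the inequality above along chains gives
$$T'_{U(x,x')}(x,x')\ge T(0,x')-T(0,x)=s'-s>\Theta(|x'-x|).$$
Additional occupied sites only decrease passage times. So the event $\{T'_{U(x,x')}(x,x')>\Theta(|x'-x|)\}$ has conditional probability at most $p$, by Proposition 3. These $n$ events depend on disjoint slabs and are therefore independent. $\square$

### 5.3 Change of measure

Let $G=(1+r)^{|R(\tau)|-1}-1$. We have $r(|R(\tau)|-1)\le G\le e^{r|R(\tau)|}-1$. Expanding the exponential and using (R1) and (R2) gives
$$\mathbb EG=\tau+O(\tau^2),\qquad\mathbb EG^2=O(\tau^2).$$
Together with (R3), Taylor's formula and Cauchy–Schwarz, this yields, for $|\alpha|\le2$,
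$$\zeta(\alpha):=\mathbb E\big[(1+G)e^{\alpha S_\tau\cdot e}\big]=1+(1+\alpha^2)\tau+O(\tau^{3/2}).\tag{7}$$

A *piece* is a marked path of duration $\tau$ whose marks are all first-visit times of that path. Give a piece with $m$ marks the probability
$$\zeta(1)^{-1}e^{X_\tau\cdot e}\,r^m(2d)^{-\tau/\lambda}.$$
These numbers sum to one, since summing $r^m$ over the possible sets of marks gives $1+G$. Let $\mathbb Q$ be the law of an infinite concatenation of independent pieces. The expansion used for (7) also gives
$$\begin{gathered}\mathbb E_{\mathbb Q}X_\tau=2\tau e+O(\tau^{3/2}),\qquad\operatorname{Cov}_{\mathbb Q}X_\tau=2\tau I+O(\tau^{3/2}),\\ \mathbb E_{\mathbb Q}\max_{s\le\tau}|X_s|^3=O(\tau^{3/2}),\qquad\mathbb Q(\text{a given piece has a mark})=\tau+O(\tau^{3/2}).\end{gathered}\tag{8}$$
In particular, under $\mathbb Q$ the blocks are almost surely finite, and they are independent and identically distributed.

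Put $\theta=1-\eta/L>0$ and
$$Z_J=\sum e^{\theta(X_u\cdot e-Vu)} .$$
The sum is over the geodesic marked paths that consist of exactly $J$ complete blocks, and $u$ denotes the duration.

Every such path is a concatenation of pieces. Its weight $r^m(2d)^{-u/\lambda}$ equals its $\mathbb Q$-probability times $\zeta(1)^{u/\tau}e^{-X_u\cdot e}$. Let $w=p$ if the first block is slow, and $w=1$ otherwise. Lemma 7 gives
$$\mathbb EZ_J\le q^J,\qquad q:=\mathbb E_{\mathbb Q}\Big[w\,\zeta(1)^{\sigma/\tau}e^{-X_\sigma\cdot e+\theta(X_\sigma\cdot e-V\sigma)}\Big].\tag{9}$$

**Lemma 8.** *For all small $r$, we have $q<1$ for every unit vector $e$.*

*Proof.* Put $Y_s=X_s\cdot e-2s$. By (7), the logarithm of the factor multiplying $w$ in (9) is
$$-\eta Y_\sigma/L+\sigma\big(\theta\kappa/L^2+O(\tau^{1/2})\big).$$
Since $\tau^{1/2}=o(L^{-3})$, we obtain
$$q\le\mathbb E_{\mathbb Q}[w\,\Xi],\qquad\Xi:=\exp\big(-\eta Y_\sigma/L+\kappa\sigma/L^2\big).$$

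*Uniform integrability.* Let $\chi=(\sigma-KL^2)/L$. Then $Y_\sigma\ge\ell-2\sigma=-2L\chi$, so
$$\Xi\le\exp\big(\kappa K+(2\eta+\kappa)\chi^+\big).$$
By (7), for $u\in\tau\mathbb N$ and $0\le\alpha\le1$,
$$\mathbb E_{\mathbb Q}e^{-\alpha Y_u}=\exp\big(u(\alpha^2+O(\tau^{1/2}))\big).$$
Fix $b>0$ and take $\alpha=b/L$. If $u=KL^2+xL\in\tau\mathbb N$ with $x\ge0$, then for small $r$,
$$\mathbb Q(\chi>x)\le\mathbb Q(Y_u<-2xL)\le e^{-2bx+(K+x/L)(b^2+1)}\le C_be^{-bx}.$$
As $b$ is arbitrary, the second moment of $\Xi$ is bounded uniformly in $e$ and in small $r$.

*The limit.* It suffices to prove $\limsup q<1$ along every sequence $r\to0$ on which $e=e_r$ converges, say to $e_\infty$. By (8) and the invariance principle for triangular arrays,
$$\big(X_{L^2s}-2L^2s\,e\big)/L\ \Longrightarrow\ \mathbf W_s,$$
where $\mathbf W$ is Brownian motion with covariance $2sI$. By Skorokhod's theorem we may assume that this convergence is almost sure and locally uniform. Put $W=\mathbf W\cdot e_\infty$. Then $\sigma/L^2\to K$ and $\Xi\to e^{\kappa K-\eta W_K}$. Also, by (8), w.h.p. every interval of length $L$ in $[0,KL^2]$ contains a mark.

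Suppose that $\mathcal D_K$ fails. By continuity there are $0<s_0<s_1<K$ with $s_1-s_0>3/4$ and
$$g:=W_{s_1}-W_{s_0}<-1 .$$
Choose marks $s=L^2s_0+O(L)$ and $s'=L^2s_1+O(L)$, and let $x,x'$ be their sites. For small $r$ both marks belong to the first block.

The component of $x'-x$ along $e$ is $2(s'-s)+(g+o(1))L$, which is of order $L^2$. The orthogonal component is $O(L)$. Hence
$$|x'-x|=2(s'-s)+(g+o(1))L\in[L^2,2L^4].$$
Since $1/v=1/2+O(L^{-2})$, for small $r$ we have
$$\Theta(|x'-x|)=s'-s+\tfrac12(g+1+o(1))L<s'-s .$$
Finally, $U(x,x')$ lies within distance $O(L^{6/5})$ of $[x,x']$. The $e$-coordinates of its points are thus in $[2s_0L^2-o(L^2),\,2s_1L^2+o(L^2)]\subset(0,\ell)$. So (6) holds and the block is slow.

Since $p\to0$, this shows that $w\mathbf 1_{\mathcal D_K^c}\to0$ in probability. By uniform integrability and Lemma 6,
$$\limsup q\le e^{\kappa K}\,\mathbb E[e^{-\eta W_K};\mathcal D_K]<1.\qquad\square$$

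### 5.4 Conclusion

Fix a small $r$ and a unit vector $e$. By (9) and Lemma 8, $\sum_JZ_J<\infty$ almost surely. So there is a finite random variable $C_*\ge0$ such that
$$X_u\cdot e\le Vu+C_*$$
for every geodesic marked path made of complete blocks.

Let $T(0,z)<\infty$, and take a geodesic marked path of duration $T(0,z)$ ending at $z$. After its last complete block, it advances by at most $\ell+a\tau/\lambda$ in direction $e$. Therefore
$$z\cdot e\le V\,T(0,z)+C_*+\ell+a\tau/\lambda\qquad\text{for all }z .$$
The shape theorem gives $h(e)\le V=2-\kappa/L^2$. Since $\kappa<\pi^2$ was arbitrary, this proves the upper bound in (1) and completes the proof of Theorem 1. $\blacksquare$

## References

1. O. S. M. Alves, F. P. Machado, S. Yu. Popov. The shape theorem for the frog model. *Ann. Appl. Probab.* 12 (2002), 533–546.
2. O. S. M. Alves, F. P. Machado, S. Yu. Popov, K. Ravishankar. The shape theorem for the frog model with random initial configuration. *Markov Process. Related Fields* 7 (2001), 525–539.
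3. E. Beckman, E. Dinan, R. Durrett, R. Huo, M. Junge. Asymptotic behavior of the Brownian frog model. *Electron. J. Probab.* 23 (2018).
4. J. Bérard, J.-B. Gouéré. Brunet–Derrida behavior of branching-selection particle systems on the line. *Comm. Math. Phys.* 298 (2010).
5. J. Berestycki, N. Berestycki, J. Schweinsberg. The genealogy of branching Brownian motion with absorption. *Ann. Probab.* 41 (2013).
6. É. Brunet, B. Derrida. Shift in the velocity of a front due to a cutoff. *Phys. Rev. E* 56 (1997), 2597–2604.
7. V. H. Can, N. Kubota, S. Nakajima. Upper tail large deviation for the first passage time in the frog model on $\mathbb Z^d$ with $d\ge2$. arXiv:2610.14678.
8. R. Durrett, J. Foo, K. Leder. Spatial Moran models, II: cancer initiation in spatially structured tissue. *J. Math. Biol.* 72 (2016).
9. A. Dvoretzky, P. Erdős. Some problems on random walk in space. *Proc. Second Berkeley Symp.* (1951), 353–367.
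10. R. Fukushima, N. Kubota. Rate of divergence of time constant for frog model with vanishing initial density. arXiv:2602.07763.
11. H. Kesten. Branching Brownian motion with absorption. *Stochastic Process. Appl.* 7 (1978).
12. T. M. Liggett, R. H. Schonmann, A. M. Stacey. Domination by product measures. *Ann. Probab.* 25 (1997), 71–95.
13. R. Lyons. A simple path to Biggins' martingale convergence for branching random walk. In *Classical and Modern Branching Processes*, Springer, 1997.
14. C. Mueller, L. Mytnik, J. Quastel. Effect of noise on front propagation in reaction-diffusion equations of KPP type. *Invent. Math.* 184 (2011).
15. M. Pain. Velocity of the $L$-branching Brownian motion. *Electron. J. Probab.* 21 (2016).
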